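# Optimality of Orthogonal/Vector AMP Among Polynomial Estimators of Sublinear Degree

Claude

*Autonomous unpublished manuscript*

**Abstract**—This paper determines the smallest mean-square error (MSE) of polynomial estimators in compressed sensing with right-orthogonally invariant sensing matrices. The estimators are polynomials in the measurements, and their coefficients may be arbitrary functions of the sensing matrix. Let $N$ be the signal dimension. For every sub-Gaussian i.i.d. signal, every bounded spectrum, and all but countably many noise levels, the state-evolution MSE of orthogonal/vector approximate message-passing is proved to be optimal among estimators of degree $o(N)$. The fixed-point need not be unique, so the result covers the hard phase, in which message-passing is inferior to the posterior mean. The range of degrees is sharp. A converse is also proved for noiseless measurements and polynomially growing degrees. For fixed degrees and symmetric signals, the characterization extends to deterministic incoherent matrices and to subsampled Hadamard matrices.

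## I. Introduction

### A. Compressed Sensing

Consider the recovery of a vector $x\in\mathbb R^N$ with independent and identically distributed (i.i.d.) elements from a known matrix $A\in\mathbb R^{M\times N}$, $M\le N$, and the measurements
$$y=Ax+w.\tag{1}$$
For Bernoulli-Gaussian signals of density $\rho$ and Gaussian matrices, stable recovery is possible at every compression rate $\delta=M/N>\rho$ [2]. Known efficient algorithms need a larger rate, called the belief-propagation (BP) threshold. The region between the two rates is the hard phase [3]. Spatial coupling removes it [3], [4], but requires freedom to design the matrix. A basic question is whether a better algorithm can remove it for a given matrix.

### B. Message-Passing

Approximate message-passing (AMP) [5] was developed for i.i.d. matrices. Orthogonal/vector AMP (OAMP/VAMP) [6]–[8] treats all right-orthogonally invariant matrices, and its MSE is described by state evolution (SE). Takeuchi's convolutional AMP (CAMP) [1] replaces the expensive linear filter of OAMP/VAMP with a matched filter and a long-memory correction. When its SE converges, it solves the same fixed-point equations. Memory AMP [9] adds a convergence guarantee.

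The Bayes-optimality claimed for these algorithms requires a unique fixed-point. In the hard phase there are several, and OAMP/VAMP stops at the worst one. For Gaussian matrices, it is conjectured that no efficient algorithm does better [10, Conjecture 1.1]. Converse results have been obtained for first-order or long-memory iterations with a bounded number of steps [11], [12], and for convex regularization [10], [13].

### C. Methodology

Polynomial estimators [14] provide a broader test of such conjectures. Degree $D$ is commonly used as a proxy for running time $e^{D}$, up to logarithmic factors in the exponent. For the spiked Wigner model, Montanari and Wein [15] proved the optimality of AMP at constant degree. Li [16] reached degree $o(N^{1/60})$, and Fu, Jones, Sohn, and Wein [17] reached degree $o(N)$. These are the closest earlier results.

Their proofs use graph expansions in independent noise entries. An orthogonally invariant matrix has dependent entries in general. Moreover, we allow arbitrary dependence on $A$, so the estimator has no low-degree expansion in $A$. We proceed in three steps.

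The first step reduces the problem to bounds on the functionals $f\mapsto\mathbb E[p(\partial)f]$, where $p(\partial)$ is a differential operator. This is a duality argument in the spirit of Sohn and Wein [18]. Rotational symmetry reduces the relevant functionals to one number for each order of differentiation.

The second step removes several signal elements at once. It expresses derivatives along these elements exactly through derivatives in a smaller system of the same type. This is a rigorous use of the cavity idea behind adaptive mean-field theory [19].

The last step solves the resulting recursion, which contracts at any variance that SE would increase. Since derivatives of order above $D$ vanish, a trivial bound loses only a factor $e^{O(D)}$. Removing a small fraction of the signal elements absorbs this loss.

### D. Contributions

The contributions are threefold. The main one (Theorems 1–3 and Corollary 1) is the exact optimal MSE at every degree $1\ll D\ll N$ for right-orthogonally invariant matrices. Improving on OAMP/VAMP by a constant requires degree $\Omega(N)$, even after unlimited preprocessing of $A$.

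The second (Theorem 4) is that no choice of singular values moves the threshold of polynomial recovery below the BP threshold. For Bernoulli-Gaussian signals this holds even without noise, at degree $o(N^{1/3})$.

The third (Theorem 5) is a fixed-degree version for deterministic incoherent matrices. It covers the Hadamard matrices simulated in [1].

### E. Organization

Section II introduces SE and states a converse for an auxiliary block model. Section III derives the results for (1), and Section IV concludes. The longer proofs are in the appendices.

### F. Notation

The variable $Z$ is standard Gaussian and independent of all others. The Hermite polynomials $\mathrm{He}_\alpha$ satisfy $\mathbb E[\mathrm{He}_\alpha(G)^2]=\alpha!$ for a standard Gaussian vector $G$. The orthogonal projection onto $W$ is $P_W$.

For a polynomial $p(z)=\sum_\alpha p_\alpha z^\alpha$, we write $p(\partial)$ for the associated differential operator and $p^{[L]}$ for the homogeneous part of degree $L$. The Fischer norm is defined by $|p|^2=\sum_\alpha\alpha!\,p_\alpha^2$. It does not depend on the choice of orthonormal coordinates.

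## II. Unified Framework

### A. Definitions and Assumptions

The first assumption is in force throughout.

**Assumption 1.** The elements of $x$ are i.i.d. copies of $X$, with $\mathbb EX=0$, $\mathbb EX^2=1$, and $\mathbb Ee^{aX^2}<\infty$ for some $a>0$. The noise is $w\sim\mathcal N(0,\sigma^2I_M)$. The variables $x$, $w$, and $A$ are independent.

**Assumption 2.** We have $\sigma>0$, and $A\sim A\Psi$ for every orthogonal $\Psi$. The empirical eigenvalue distribution of $A^{\mathrm T}A$ converges weakly in probability to a deterministic law $\mu$ that is not concentrated at zero. For some $\lambda_+<\infty$, $\Pr(\|A\|^2\le\lambda_+)\to1$.

**Definition 1.** The degree-$D$ minimum MSE is
$$\mathrm{MMSE}_D(A)=\inf_f\frac1N\mathbb E\big[\|f(y)-x\|^2\,\big|\,A\big],\tag{2}$$
where the components of $f:\mathbb R^M\to\mathbb R^N$ are polynomials of degree at most $D$.

The infimum is taken separately for each $A$. Thus, a lower bound on (2) applies in particular to all polynomials of degree $D$ in $(A,y)$.

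### B. State Evolution

Let $\mathrm{mmse}(\tau)$ be the minimum MSE for estimating $X$ from $X+\sqrt\tau Z$. It is continuous and lies in $(0,\tau)$. Define
$$\phi(v)=\left(\int\frac{\lambda\,d\mu(\lambda)}{\sigma^2+v\lambda}\right)^{-1}-v,\qquad \psi(\tau)=\left(\frac1{\mathrm{mmse}(\tau)}-\frac1\tau\right)^{-1},$$
$$T=\psi\circ\phi,\qquad \mathcal E(v)=\int\frac{\sigma^2v}{\sigma^2+v\lambda}\,d\mu(\lambda).$$
The SE of OAMP/VAMP [7], [8] is $v_{t+1}=T(v_t)$ with $v_0=1$, and its MSE in iteration $t$ is $\mathrm{mmse}(\phi(v_t))$. Let $v_\dagger=\sup\{v>0:T(v)>v\}$.

**Lemma 1.**

1. $\psi(\tau)$ is the minimum of $\mathbb E[(f(Y)-X)^2]$ subject to $\mathbb E[Zf(Y)]=0$, where $Y=X+\sqrt\tau Z$.
2. The sequence $v_t$ decreases to the largest fixed-point $v_*$ of $T$, and $\mathrm{mmse}(\phi(v_*))=\mathcal E(v_*)$.
3. We have $0<v_\dagger\le v_*$, with $v_\dagger=v_*$ for all but countably many $\sigma$.

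*Proof:* Put $\hat X=\mathbb E[X|Y]$ and $d=\mathrm{mmse}(\tau)$. The constraint says that $f(Y)$ is orthogonal to $Y-\hat X$. Since $\mathbb E(Y-\hat X)^2=\tau-d$ and $\mathbb E[(Y-\hat X)\hat X]=d$, the minimum is $d+d^2/(\tau-d)=\psi(\tau)$. Taking $f=0$ gives $\psi\le1$.

Let $\tau<\tau'$. Averaging the minimizer for $\tau'$ over Gaussian noise of variance $\tau'-\tau$ gives a feasible function for $\tau$. Jensen's inequality yields $\psi(\tau)\le\psi(\tau')$. Equality forces the minimizer to be constant, so that $\psi(\tau')=1$. The posterior mean is then linear, and $X$ is Gaussian. In that case $\psi\equiv1$.

The Cauchy-Schwarz inequality gives $\phi'\ge0$. Thus, $T$ is continuous and nondecreasing on $[0,\infty)$, with values in $(0,1]$. Together with $1/\mathcal E(v)=1/v+1/\phi(v)$, this proves 2) and the inequalities in 3).

For Gaussian $X$ we have $v_\dagger=v_*=1$. Otherwise $T$ is strictly increasing in $\sigma$, so $v_\dagger(\sigma_2)\ge v_*(\sigma_1)$ for $\sigma_1<\sigma_2$. The open intervals $(v_\dagger(\sigma),v_*(\sigma))$ are therefore disjoint, and only countably many are nonempty. ∎

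We call $\sigma$ *non-critical* if $v_\dagger=v_*$. This holds, for example, when $T'(v_*)<1$.

### C. General Block Model

Fix $m\ge2$ and $0\le k_1\le\dots\le k_m$ with $k_m>0$. Let $E=E_1\oplus\dots\oplus E_m$ be an orthogonal sum of Euclidean spaces with dimensions $n=(n_1,\dots,n_m)$. Write $P_\nu=P_{E_\nu}$ and $K=\sum_\nu k_\nu P_\nu$. The block model is
$$u=\sum_ix_io_i+\omega,\qquad\omega\sim\mathcal N(0,K),\tag{3}$$
where $O=(o_i)$ is a Haar-distributed orthonormal basis of $E$, and $O$, $x$, $\omega$ are independent. Define $\mathrm{MMSE}_D(O)$ as in (2), with $u$ in place of $y$. The counterparts of $\phi$ and $\mathcal E$ are
$$\phi_k(v)=\Big(\frac1m\sum_\nu\frac1{k_\nu+v}\Big)^{-1}-v,\qquad\mathcal E_k(v)=\frac1m\sum_\nu\frac{k_\nu v}{k_\nu+v}.$$
For a polynomial $p$ on $E$, let
$$\|p\|_O=\sup\big\{\mathbb E[(p(\partial)f)(u)|O]:\ \deg f\le D,\ \mathbb E[f(u)^2|O]\le1\big\}.\tag{4}$$

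**Definition 2.** Let $r(z)=\|P_1z\|^2$. The model is $(\Lambda,\beta)$-regular up to dimension $N$ if the following hold for every $n$ with $\sum_\nu n_\nu\le N$ and every $O$:
$$\|p\|_O^2\le\Lambda^l|p|^2\quad\text{for homogeneous $p$ of degree $l$},\tag{5}$$
$$\|rp\|_O\le\beta\|p\|_O\quad\text{for all $p$}.\tag{6}$$

**Lemma 2.**

1. If $k_1>0$, regularity holds with $\Lambda=1/k_1$ and $\beta=\sqrt{D(D+N)}/k_1$.
2. Suppose that, for some $C$ and $\chi>1$, every univariate polynomial $g$ satisfies
$$\mathbb E[g'(X)^2]\le C(\deg g)^\chi\,\mathbb E[g(X)^2].\tag{7}$$
Then regularity holds with $\Lambda=C'D^\chi$ and $\beta=\sqrt N\Lambda$, also for $k_1=0$.

*Proof:* See Appendix A-A. ∎

**Theorem 1.** Suppose that $v>0$ satisfies $\psi(\phi_k(v))>v$. Then there is $c>0$ with the following property. Let $\sum_\nu n_\nu=N$, $n_\nu=N/m+O(1)$, and $D\ge1$. Suppose that the model is $(\Lambda,\beta)$-regular up to dimension $N$, where $D$, $\Lambda$, and $\beta$ may depend on $N$ and satisfy
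$$D\log(3+\Lambda)\le cN,\qquad\beta\le cN.$$
Then $\liminf_{N\to\infty}\mathbb E[\mathrm{MMSE}_D(O)]\ge\mathcal E_k(v)$.

*Proof:* See Appendix A. ∎

## III. Signal Recovery

### A. Optimality of OAMP/VAMP

Every variance that SE would increase is a barrier for polynomial estimators.

**Theorem 2.** Suppose that Assumption 2 holds and that $v>0$ satisfies $T(v)>v$. Then there is $c>0$ such that
$$\liminf_{N\to\infty}\mathbb E[\mathrm{MMSE}_{\lfloor cN\rfloor}(A)]\ge\mathcal E(v).$$

*Proof:* We first compare (1) with (3). Order the eigenvalues of $A^{\mathrm T}A$ as $\lambda_1\ge\dots\ge\lambda_N$. Let $E_\nu$ be spanned by the coordinates $i\in((\nu-1)N/m,\nu N/m]$, and suppose that
$$\lambda_iK_{ii}\le\sigma^2\quad\text{for all }i.\tag{8}$$
For an independent Haar matrix $\Psi$, the singular-value decomposition gives $A\Psi=U\Sigma O$, where $O$ is Haar given $A$. By (8), the measurement $A\Psi x+w$ can be generated as $U\Sigma u+w'$ with independent Gaussian noise $w'$. Averaging an estimator over $w'$ increases neither its degree nor its MSE. Hence
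$$\mathbb E[\mathrm{MMSE}_D(A)]\ge\Pr(\text{(8) holds})\,\mathbb E[\mathrm{MMSE}_D(O)].\tag{9}$$

We next choose $k$. Let $q(s)=\inf\{\lambda\ge0:\mu((\lambda,\infty))<s\}$, and put
$$\ell_1=\lambda_++1,\qquad\ell_\nu=q\Big(\frac{\nu-1}m\Big)+\frac1m\quad(\nu\ge2),\qquad k_\nu=\frac{\sigma^2}{\ell_\nu}.$$
Since $\mu([\ell_\nu,\infty))<(\nu-1)/m$ for $\nu\ge2$, (8) holds with probability tending to one. The empirical law of $(\ell_\nu)$ tends to $\mu$ as $m\to\infty$, so $\phi_k\to\phi$ and $\mathcal E_k\to\mathcal E$ pointwise.

Choose $v'>v$ with $T(v')>v'$. Then choose $m$ so large that $\psi(\phi_k(v'))>v'$ and $\mathcal E_k(v')\ge\mathcal E(v)$. The claim follows from (9), Lemma 2, and Theorem 1 applied at $v'$. ∎

**Theorem 3.** Under Assumption 2, for every $\epsilon>0$ there is a constant $D$ such that
$$\Pr\big(\mathrm{MMSE}_D(A)\le\mathcal E(v_*)+\epsilon\big)\to1.$$

*Proof:* See Appendix B. ∎

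The two theorems give the main result.

**Corollary 1.** Suppose that Assumption 2 holds and that $\sigma$ is non-critical. If $D\to\infty$ and $D=o(N)$, then
$$\mathrm{MMSE}_D(A)\to\mathcal E(v_*)\quad\text{in }L^1.$$

*Proof:* Letting $v$ approach $v_\dagger$ in Theorem 2 gives $\liminf\mathbb E[\mathrm{MMSE}_D(A)]\ge\mathcal E(v_*)$. By Theorem 3 and $\mathrm{MMSE}_D\le1$, the positive part of $\mathrm{MMSE}_D(A)-\mathcal E(v_*)$ tends to zero in mean. ∎

In particular, CAMP is asymptotically unbeaten by estimators of degree $o(N)$ whenever it reaches the fixed-point of OAMP/VAMP at a non-critical noise level.

### B. Linear Degree

The next statement shows that the restriction on the degree is needed. Its analogue for the spiked Wigner model is in [17].

**Proposition 1.** Let $\sigma'>\sigma>0$. There is $C$ such that, uniformly over $\|A\|^2\le\lambda_+$, $\mathrm{MMSE}_{\lceil CN\rceil}(A)$ is at most the Bayes MSE at noise level $\sigma'$, plus $o(1)$.

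*Proof:* Put $\eta=\sigma'^2-\sigma^2$. Let $g$ be the posterior mean at noise level $\sigma'$, clipped element-wise to $[-N,N]$. Clipping costs at most $4\mathbb E[X^21_{|X|>N}]=o(1)$. By Jensen's inequality, $\bar g(y)=\mathbb E_G\,g(y+\sqrt\eta G)$ has no larger MSE at noise level $\sigma$.

Let $\gamma_s=\mathcal N(0,sI_M)$ with $s=\sigma^2+\lambda_+/(2a)$. Given $A$, the density of $y$ with respect to $\gamma_s$ is at most
$$(s/\sigma^2)^{M/2}\,\mathbb E\exp\frac{\|Ax\|^2}{2(s-\sigma^2)}\le e^{C_1N}.$$
The map $g\mapsto\bar g$ sends the Hermite polynomials of degree $l$ for $\gamma_{s+\eta}$ to those for $\gamma_s$, and multiplies their squared norms by $(s/(s+\eta))^l$. Truncating $\bar g$ at degree $D$ thus produces a mean-square difference of at most $N^2e^{C_1N}(s/(s+\eta))^D$ per element. This vanishes for $D=\lceil CN\rceil$ and large $C$. ∎

### C. Compression Limit

With the convention $\sup\emptyset=0$, define
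$$\tau_\delta=\sup\{\tau>0:\mathrm{mmse}(\tau)>\delta\tau\},\qquad\delta_{\mathrm{BP}}=\sup_{\tau>0}\frac{\mathrm{mmse}(\tau)}\tau.$$
Then $\tau_\delta>0$ exactly when $\delta<\delta_{\mathrm{BP}}$. Apart from tangential fixed-points, $\delta\tau_\delta$ is the limiting MSE of the noiseless SE $\tau_{t+1}=\mathrm{mmse}(\tau_t)/\delta$ of AMP.

**Theorem 4.** Let $M/N\to\delta\in(0,1)$. Then $\liminf\mathbb E[\mathrm{MMSE}_D(A)]\ge\delta\tau_\delta$ in each of the following cases:

1. Assumption 2 holds and $D=o(N)$.
2. $\sigma=0$, $A$ is right-orthogonally invariant, (7) holds, and $D=o(N^{1/(2\chi)})$.

*Proof:* Take $\tau$ with $\mathrm{mmse}(\tau)>\delta\tau$, and put $v=\delta\tau/(1-\delta)$. Then $\psi(\tau)>v$.

In case 1), $\mu(\{0\})\ge1-\delta$ gives $\phi(v)\ge\tau$ and $\mathcal E(v)\ge\delta\tau$. Theorem 2 applies.

In case 2), set $k_\nu=0$ for $\nu\le\lfloor\delta m\rfloor+1$ and $k_\nu=m$ otherwise. Then (8), and hence (9), holds for large $N$. As $m\to\infty$, we have $\phi_k(v)\to\tau$ and $\mathcal E_k(v)\to\delta\tau$. Theorem 1 and the second part of Lemma 2 apply for every large fixed $m$. ∎

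**Example 1.** Let $X\sim\gamma:=\mathcal N(0,1/\rho)$ with probability $\rho\in(0,1)$, and $X=0$ otherwise. The orthonormal Hermite polynomials satisfy $h_l'(0)^2=O(\sqrt l)$. For $\deg g\le D$, both $g'(0)^2$ and $\int g'^2d\gamma$ are therefore $O(D^{3/2})\int g^2d\gamma$. Thus, (7) holds with $\chi=3/2$, and the noiseless converse holds for $D=o(N^{1/3})$.

For this signal, $\mathrm{mmse}(\tau)$ is $\rho\tau/(1+\rho\tau)$ plus a term due to the unknown support. Observations of size $\sqrt\tau$ contribute order $\tau^{3/2}$ to that term as $\tau\to0$, so $\delta_{\mathrm{BP}}>\rho$. For Gaussian matrices and $\delta>\rho$, the asymptotic Bayes MSE is $O(\sigma^2)$ [2]. Consequently, for $\rho<\delta<\delta_{\mathrm{BP}}$ and small $\sigma>0$, degree $\Theta(N)$ is necessary and sufficient for reaching the MSE $\delta\tau_\delta/2$.

### D. Structured Sensing Matrices

Definition 1 needs no randomness in $A$. We use an incoherence condition of the type introduced in [20].

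**Definition 3.** A deterministic sequence $A$ is *incoherent with spectrum $\mu$* if $\|A\|$ is bounded, the eigenvalue distribution of $S=A^{\mathrm T}A$ tends to $\mu$, and, for every $l\in\mathbb N$ and $\epsilon>0$,
$$\max_{i,j}\big|(S^l)_{ij}-N^{-1}\mathrm{Tr}(S^l)\delta_{i,j}\big|=O(N^{-1/2+\epsilon}).$$

An example is a bounded diagonal matrix with a limiting spectrum, multiplied by a normalized Hadamard matrix with randomly permuted rows. It is incoherent almost surely, by Hoeffding's inequality for sampling without replacement.

**Theorem 5.** Suppose that $X\sim-X$, $\sigma>0$, and $A$ is incoherent with a spectrum $\mu$ not concentrated at zero. For each fixed $D$, $\mathrm{MMSE}_D(A)$ converges to a limit $e_D$ that depends on the matrices only through $\mu$. Furthermore,
$$\mathcal E(v_\dagger)\le\lim_{D\to\infty}e_D\le\mathcal E(v_*).$$
The two bounds coincide for non-critical $\sigma$.

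*Proof:* See Appendix C. ∎

## IV. Conclusions

For right-orthogonally invariant matrices, the fixed-point of OAMP/VAMP is the exact limit of estimation at sublinear degree, whether or not it is Bayes-optimal. Preprocessing the matrix does not improve this limit, and designing its spectrum does not lower the BP threshold.

The converse concerns polynomial estimators, and is not a lower bound for all polynomial-time algorithms. Three cases remain open: the countably many critical noise levels, degree $o(N)$ without noise, and polynomially growing degree for Hadamard matrices.

## Appendix A. Proof of Theorem 1

### A. Formulation

We recall standard facts on harmonic polynomials on $\mathbb R^d$ [22, Ch. 1]. Multiplication by $r=\|z\|^2$ is the Fischer adjoint of the Laplacian $\Delta$. A homogeneous polynomial of degree $L$ is an orthogonal sum $\sum_jr^jh_j$, where $h_j$ is harmonic and homogeneous of degree $L-2j$. For homogeneous harmonic $h$,
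$$\Delta(r^jh)=2j(d+2\deg h+2j-2)\,r^{j-1}h.\tag{10}$$
Hence every homogeneous $p$ of degree $L$ satisfies
$$|\Delta p|^2=\langle p,r\Delta p\rangle\le L(L+d)|p|^2.\tag{11}$$
For $d\ge3$, the harmonic polynomials of each degree form an irreducible representation of the orthogonal group, and different degrees are inequivalent.

*Proof of Lemma 2:* Fix $O$, and let $\Delta_1=r(\partial)$. For (6), it suffices to show $\mathbb E(\Delta_1f)^2\le\beta^2\mathbb Ef^2$ whenever $\deg f\le D$.

For 1), write $\omega=\sqrt{k_1}G+\omega'$ with independent summands. Integration by parts gives $\mathbb E[\partial^\alpha f]=k_1^{-|\alpha|/2}\mathbb E[\mathrm{He}_\alpha(G)f]$, which implies (5). The map $z^\alpha\mapsto\mathrm{He}_\alpha$ is an isometry from the Fischer norm to the Gaussian $L^2$ norm, and it commutes with derivatives. Conditioning on everything except $P_1G$ and using (11) gives (6).

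For 2), expand $g$ in the orthonormal polynomials of $X$, with coefficients $g_l$, $l\le D$. Apply (7) to each block $2^j\le l<2^{j+1}$. The triangle and Cauchy-Schwarz inequalities give
$$\mathbb E[g'(X)^2]\le C'D^{\chi-1}\sum_llg_l^2.$$
Apply this to each $x_i$, conditionally on $\omega$ and the other elements, and sum over $i$. Since the total degree is at most $D$, we get $\mathbb E\|\nabla f\|^2\le\Lambda\mathbb Ef^2$ with $\Lambda=C'D^\chi$. Iteration gives $\mathbb E\|\nabla^lf\|_{\mathrm F}^2\le\Lambda^l\mathbb Ef^2$ in the Frobenius norm. Finally, the absolute value of $p(\partial)f$ is at most $|p|\,\|\nabla^lf\|_{\mathrm F}$, and that of $\Delta_1f$ is at most $\sqrt N\|\nabla^2f\|_{\mathrm F}$. ∎

From now on, assume regularity. Then (4) is the dual norm of a bounded functional, so it is a Hilbert seminorm in $p$. It vanishes on monomials of degree above $D$. For $n_1\ge\max\{D,3\}$, define
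$$Q_n(p)=\mathbb E\|p\|_O^2,\qquad M_l(n)=Q_n(z_1\cdots z_l)\quad(0\le l\le D),$$
where $z_1,\dots,z_{n_1}$ are orthonormal coordinates on $E_1$. Note that $M_0=1$.

A rotation of $E_1$ preserves $K$ and the law of $O$, so it preserves $Q_n$. By Schur's lemma, every harmonic polynomial $h$ on $E_1$ satisfies
$$Q_n(h)=\sum_{l\le D}M_l(n)\,|h^{[l]}|^2.\tag{12}$$

### B. Polynomials in Few Variables

**Lemma 3.** Let $\Gamma,\varrho,\epsilon>0$. Suppose that $M_l(n)\le\Gamma\varrho^l$ for $0\le l\le D$, and that $\beta\le2n_1\varrho\epsilon(1-e^{-\epsilon})$. If $p$ depends only on the coordinates in a $d$-dimensional subspace of $E_1$, then
$$Q_n(p)\le\Gamma e^{2\epsilon(d+1)}\sum_L(e^{2\epsilon}\varrho)^L|p^{[L]}|^2.$$

*Proof:* We may assume $\deg p\le D$. Decompose $p^{[L]}=\sum_jr^jh_{L,j}$ on $E_1$. By (10), the harmonic component of $\Delta^jp^{[L]}$ is $h_{L,j}$ times a number that is at least $(2n_1)^jj!$. Applying (11) in dimension $d$ gives
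$$|h_{L,j}|\le\frac{(L+d)^j}{(2n_1)^jj!}|p^{[L]}|\le\frac{e^{\epsilon(L+d)}}{(2n_1\epsilon)^j}|p^{[L]}|.$$
The triangle inequality, (6), and (12) now yield
$$\sqrt{Q_n(p)}\le\sum_j\beta^jQ_n\Big(\sum_Lh_{L,j}\Big)^{1/2}\le\sum_j\Big(\frac\beta{2n_1\epsilon\varrho}\Big)^j\Big(\Gamma\sum_L\varrho^Le^{2\epsilon(L+d)}|p^{[L]}|^2\Big)^{1/2}.$$
The geometric series is at most $e^\epsilon$. ∎

### C. Local Channel

In $\mathbb R^m$, put
$$e=m^{-1/2}(1,\dots,1)^{\mathrm T},\qquad K_0=\mathrm{diag}(k_1,\dots,k_m),\qquad\Omega=K_0+v(I-ee^{\mathrm T}).$$
The matrix $\Omega$ is positive definite because $k_m>0$. Write $\hat\varrho=1/(k_1+v)$. For $\theta\in(0,1]$, consider the channel
$$Y=Xe+\xi,\qquad\xi\sim\mathcal N(0,\theta\Omega).$$

Let $b\in\mathbb R^m$. Integrating by parts in $\xi$ and conditioning on $Y$ gives functions $S_\kappa$ such that, for all polynomials $F$,
$$\mathbb E[(b\cdot\nabla)^\kappa F(Y)]=\mathbb E[S_\kappa(Y)F(Y)],\qquad I_\kappa(b):=\mathbb ES_\kappa^2\le\kappa!\,\big(b^{\mathrm T}(\theta\Omega)^{-1}b\big)^\kappa.\tag{13}$$
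We use the two directions $b_1=m^{-1/2}(1,0,\dots,0)^{\mathrm T}$ and $b_2=K_0e$. The next lemma is the only place where the hypothesis on $v$ is used.

**Lemma 4.** There is $\theta<1$ such that
$$mI_1(b_1)<\hat\varrho,\qquad I_1(b_2)<\frac1m\sum_\nu k_\nu-\mathcal E_k(v).\tag{14}$$

*Proof:* The observation $Y$ is equivalent to a scalar Gaussian observation of $X$ with noise variance $\tau=\theta/(e^{\mathrm T}\Omega^{-1}e)$. Since $\Omega+vee^{\mathrm T}=K_0+vI$, the Sherman-Morrison formula gives $\tau=\theta\phi_k(v)$.

We have $S_1=b^{\mathrm T}(\theta\Omega)^{-1}\mathbb E[\xi|Y]$, and $\mathbb E[\xi|Y]$ has covariance $\theta\Omega-\mathrm{mmse}(\tau)ee^{\mathrm T}$. The same formula gives
$$I_1(b)=b^{\mathrm T}\big(\theta\Omega+\psi(\tau)ee^{\mathrm T}\big)^{-1}b.$$
At $\theta=1$, the matrix in parentheses is $K_0+vI+\{\psi(\phi_k(v))-v\}ee^{\mathrm T}$, and the expression in braces is positive. Thus, $I_1(b)<b^{\mathrm T}(K_0+vI)^{-1}b$ whenever $b^{\mathrm T}(K_0+vI)^{-1}e\ne0$. For $b_1$ and $b_2$, this is (14). The claim follows by continuity in $\theta$. ∎

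Fix this $\theta$, and fix $\eta\in(0,1)$ such that
$$\eta(k_m+v)\le(1-\theta)(1-\eta)\lambda_{\min}(\Omega).\tag{15}$$

### D. Removal of Signal Elements

For $s\le\min_\nu n_\nu$, let $\mathcal G$ be the event
$$\big\|m\,(o_i^{\mathrm T}P_\nu o_j)_{i,j\le s}-I_s\big\|\le\eta\quad\text{for all }\nu.$$
Put $o_i(b)=\sqrt m\sum_\nu[b]_\nu P_\nu o_i$, where $[b]_\nu$ is the $\nu$th element of $b$. Then $o_i(e)=o_i$, $o_i(b_1)=P_1o_i$, and $o_i(b_2)=Ko_i$.

**Lemma 5.** Let $n'=n+s(m-2,-1,\dots,-1)$. Suppose that
$$Q_{n'}(p)\le\Gamma'\sum_L\hat\varrho^L|p^{[L]}|^2\tag{16}$$
for every $p$ depending on an $s(m-1)$-dimensional subspace of the first block. Then $q(z)=\prod_{i\le s}(o_i(b)\cdot z)^{\kappa_i}$ satisfies
$$\mathbb E\big[1_{\mathcal G}\|q\|_O^2\big]\le\Gamma'\prod_{i\le s}I_{\kappa_i}(b).$$

*Proof:* Condition on $o_1,\dots,o_s$ satisfying $\mathcal G$.

*Step 1: A smaller block model.* Define
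$$\mathcal V=\mathrm{span}\{o_i:i\le s\},\qquad\mathcal F=\mathrm{span}\{P_\nu o_i:i\le s,\ \nu\le m\},\qquad W=\mathcal F\cap\mathcal V^\perp.$$
Their dimensions are $s$, $sm$, and $s(m-1)$, and $\mathcal F$ is invariant under every $P_\nu$. Split $E'=\mathcal V^\perp$ into the blocks
$$E_1'=W\oplus(E_1\cap\mathcal F^\perp),\qquad E_\nu'=E_\nu\cap\mathcal F^\perp\quad(\nu\ge2).$$
These have dimensions $n'$. Let $K'=\sum_\nu k_\nu P_{E_\nu'}$. Because $k_1$ is the smallest noise variance, $K-K'=KP_{\mathcal F}-k_1P_W$ is positive semidefinite. We can therefore write $u=u'+\zeta$ with independent terms
$$u'=\sum_{i>s}x_io_i+\mathcal N(0,K'),\qquad\zeta=\sum_{i\le s}x_io_i+\mathcal N(0,K-K')\in\mathcal F.$$
The vectors $O'=(o_i)_{i>s}$ form a Haar basis of $E'$. Thus, $u'$ follows the block model with dimensions $n'$, and $\zeta$ is independent of $(O',u')$.

*Step 2: Comparison with local channels.* Let $G$ be an independent standard Gaussian vector in $W$, and put $\tilde Y=\zeta+\hat\varrho^{-1/2}G$. This is $\sum_{i\le s}x_io_i$ plus Gaussian noise with covariance $K+vP_W$ on $\mathcal F$.

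Define $\Phi:(\mathbb R^m)^s\to\mathcal F$ by $\Phi(y_1,\dots,y_s)=\sum_io_i(y_i)$. The operator $\Phi\Phi^{\mathrm T}$ commutes with $K$, and its eigenvalues on $\mathcal F$ lie in $[1-\eta,1+\eta]$. On $\mathcal F$, we have
$$\Phi(I_s\otimes\Omega)\Phi^{\mathrm T}=(K+vI)\Phi\Phi^{\mathrm T}-vP_{\mathcal V}\preceq K+vP_W+\eta(k_m+v)I.$$
The left-hand side is at least $(1-\eta)\lambda_{\min}(\Omega)I$. By (15),
$$\theta\,\Phi(I_s\otimes\Omega)\Phi^{\mathrm T}\preceq K+vP_W.$$
Hence $\tilde Y$ has the law of $\Phi(Y_1,\dots,Y_s)$ plus independent Gaussian noise, where the $Y_i$ are independent copies of $Y$. Apply (13) to each $Y_i$, and let $S$ be the conditional expectation of $\prod_iS_{\kappa_i}(Y_i)$ given this sum. For all polynomials $F$ on $\mathcal F$,
$$\mathbb E[q(\partial)F(\tilde Y)]=\mathbb E[S(\tilde Y)F(\tilde Y)],\qquad\mathbb ES^2\le\prod_iI_{\kappa_i}(b).\tag{17}$$

*Step 3: Elimination of $G$.* In orthonormal coordinates $z_W$ on $W$, set
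$$c_\alpha(\zeta)=\frac{\mathbb E[S(\tilde Y)\mathrm{He}_\alpha(G)|\zeta]}{\alpha!},\qquad p_\zeta(z)=\sum_{|\alpha|\le D}c_\alpha(\zeta)\hat\varrho^{-|\alpha|/2}z_W^\alpha.$$
Bessel's inequality gives
$$\mathbb E\sum_L\hat\varrho^L|p_\zeta^{[L]}|^2=\mathbb E\sum_{|\alpha|\le D}\alpha!\,c_\alpha^2\le\mathbb ES^2.\tag{18}$$
For $\deg F\le D$, let $\bar F=\mathbb E_GF(\cdot+\hat\varrho^{-1/2}G)$. The Hermite expansion in $G$ is
$$F(\tilde Y)=\sum_{|\alpha|\le D}\frac{\hat\varrho^{-|\alpha|/2}}{\alpha!}\,\partial_W^\alpha\bar F(\zeta)\,\mathrm{He}_\alpha(G).$$
Substituting this into (17) yields
$$\mathbb E[q(\partial)\bar F(\zeta)]=\mathbb E[(p_\zeta(\partial)\bar F)(\zeta)].\tag{19}$$
The map $F\mapsto\bar F$ preserves the top-degree part, so it is a bijection on polynomials of degree at most $D$. Thus, (19) holds for every such polynomial $\bar F$.

*Step 4: Conclusion.* Fix $O'$ and a polynomial $f$ on $E$ of degree at most $D$. Use (19) with $\bar F=\mathbb E_{u'}f(u'+\cdot)$. Since $W\subset E'$, the operator $p_\zeta(\partial)$ acts on the restriction of $f(\cdot+\zeta)$ to $E'$. Therefore,
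$$\mathbb E[q(\partial)f(u)]\le\mathbb E_\zeta\Big[\|p_\zeta\|_{O'}\big(\mathbb E_{u'}f(u'+\zeta)^2\big)^{1/2}\Big]\le\big(\mathbb E_\zeta\|p_\zeta\|_{O'}^2\big)^{1/2}\big(\mathbb Ef(u)^2\big)^{1/2}.$$
This proves $\|q\|_O^2\le\mathbb E_\zeta\|p_\zeta\|_{O'}^2$. The polynomial $p_\zeta$ does not depend on $O'$, and $W\subset E_1'$. Averaging over $O'$ and using (16)–(18) completes the proof. ∎

### E. Proof by Induction

*Constants.* Write $I_\kappa=I_\kappa(b_1)$. By Lemma 4, we can choose $\epsilon>0$ with
$$e^{(2m+6)\epsilon}mI_1\le\hat\varrho,\qquad e^{2m\epsilon}I_1(b_2)\le\frac1m\sum_\nu k_\nu-\mathcal E_k(v).\tag{20}$$
Put $\varrho=e^{-2\epsilon}\hat\varrho$ and $\Lambda_1=\max\{1,\Lambda/\varrho\}$. By (13) and $I_1>0$, there is $C_1$ such that $I_\kappa\le\kappa!\,C_1^{\kappa-1}I_1$ for all $\kappa\ge1$.

Let $n(t)=n+t(m-2,-1,\dots,-1)$, whose total dimension is $N-t$. Let $J=\lfloor\gamma N\rfloor$, where $\gamma\in(0,1/4)$ is so small that, for large $N$ and all $0\le t\le2J$,
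$$n_\nu(t)\ge J+3,\qquad\Big|\frac{mn_\nu(t)}{N-t}-1\Big|\le\frac\eta2,\qquad N\le me^\epsilon(n_1(t)-J).$$

In each of these models, and for every $s\le D\le J$,
$$\Pr(\mathcal G^c)\le\pi_N:=2m\,9^De^{-c_1N},$$
where $c_1>0$ depends only on $m$ and $\eta$. Indeed, for a fixed unit vector $a\in\mathbb R^s$, the vector $\sum_ia_io_i$ is uniform on the sphere. By concentration on the sphere, $\|P_\nu\sum_ia_io_i\|^2$ deviates from its mean by more than $\eta/(4m)$ with probability at most $2e^{-c_1N}$. A union bound over $\nu$ and a $1/4$-net of size $9^s$ gives the claim [23, Chs. 4–5].

Finally, choose $c$ in Theorem 1 so small that, for large $N$, the condition on $\beta$ in Lemma 3 holds in all these models, and
$$D\le J,\qquad2C_1D\le(e^\epsilon-1)NI_1,\qquad\Lambda_1^D\le e^{\epsilon(J-1)},\qquad\pi_N(2me^\epsilon\Lambda_1)^D\to0.\tag{21}$$

*Induction.* We prove, by downward induction on $t\in\{0,\dots,J+D\}$, that
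$$M_l(n(t))\le\Gamma_t\varrho^l\quad(0\le l\le D),\qquad\Gamma_t:=\max\{1,\Lambda_1^De^{-\epsilon(J-t)}\}.\tag{22}$$
For $t\ge J$ this follows from (5), and for $l=0$ it is trivial. Let $t<J$ and $1\le l\le D$.

Since $\sum_i(P_1o_i)(P_1o_i)^{\mathrm T}=P_1$, Parseval's identity gives, for each $O$,
$$\sum_{j_1,\dots,j_l\le n_1(t)}\|z_{j_1}\cdots z_{j_l}\|_O^2=\sum_{i_1,\dots,i_l\le N-t}\Big\|\prod_{a=1}^l(P_1o_{i_a}\cdot z)\Big\|_O^2.\tag{23}$$
Keeping only distinct indices, the mean of the left-hand side is at least
$$(n_1(t)-D)^lM_l(n(t))\ge\big(N/(me^\epsilon)\big)^lM_l(n(t)).$$

Consider a tuple on the right-hand side with $s$ distinct indices, of multiplicities $\kappa_i$. By exchangeability, we may take these indices to be $1,\dots,s$. The induction hypothesis at $t+s$ and Lemma 3 give (16) with
$$\Gamma'=\Gamma_{t+s}e^{2\epsilon(s(m-1)+1)}\le\Gamma_te^{(2m+1)\epsilon l}.$$
On $\mathcal G$ we use Lemma 5, and on $\mathcal G^c$ we use (5). The squared Fischer norm of the product is at most $\prod_i\kappa_i!$, because replacing $z$ with $P_1z$ only deletes monomials. The mean contribution of the tuple is thus at most
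$$\Gamma_te^{(2m+1)\epsilon l}\prod_iI_{\kappa_i}+\pi_N\Lambda^l\prod_i\kappa_i!.$$

To sum over tuples, replace $I_\kappa$ by $\kappa!\,C_1^{\kappa-1}I_1$ and append the indices one at a time. A new index multiplies the weight by $I_1$. An index already used $\kappa$ times multiplies it by $(\kappa+1)C_1\le2\kappa C_1$. The same counting applies to $\prod_i\kappa_i!$, and we obtain
$$\sum_{\text{tuples}}\prod_iI_{\kappa_i}\le(NI_1+2C_1D)^l\le(e^\epsilon NI_1)^l,\qquad\sum_{\text{tuples}}\prod_i\kappa_i!\le(2N)^l.$$
Combining these bounds in (23), and using (20) and (21), gives for large $N$
$$\begin{aligned}M_l(n(t))&\le\Gamma_t\big(e^{(2m+3)\epsilon}mI_1\big)^l+\pi_N(2me^\epsilon\Lambda)^l\\&\le e^{-\epsilon}\Gamma_t\varrho^l+(1-e^{-\epsilon})\varrho^l\le\Gamma_t\varrho^l.\end{aligned}$$
This proves (22). By (21), $\Gamma_1=1$.

### F. Evaluation of the MSE

We have $x_1=o_1\cdot u-o_1\cdot\omega$, and $o_1\cdot u$ is a polynomial of degree one. Thus, $x_1$ and $o_1\cdot\omega$ have the same minimum MSE at degree $D$. Stein's identity gives $\mathbb E[(o_1\cdot\omega)f(u)|O]=\mathbb E[Ko_1\cdot\nabla f(u)|O]$. By exchangeability,
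$$\mathbb E[\mathrm{MMSE}_D(O)]=\frac{\mathrm{Tr}K}N-\mathbb E\|Ko_1\cdot z\|_O^2.$$
Apply Lemma 3 at $t=1$, where $\Gamma_1=1$, and then Lemma 5 with $s=1$ and $b=b_2$. Using (5) on $\mathcal G^c$, we get
$$\mathbb E\|Ko_1\cdot z\|_O^2\le e^{2m\epsilon}I_1(b_2)+\pi_N\Lambda k_m^2.$$
The last term vanishes by (21). Since $\mathrm{Tr}K/N\to m^{-1}\sum_\nu k_\nu$, (20) proves Theorem 1. ∎

## Appendix B. Proof of Theorem 3

We run OAMP/VAMP with polynomial denoisers and analyze it by the conditioning technique of [1], [7], [8]. As in [24], small perturbations keep the Gram matrices nonsingular. Write $A=U\Sigma V^{\mathrm T}$. We may assume that $V$ is Haar and independent of $(U,\Sigma)$, and that $\|A\|^2\le\lambda_+$.

### A. Algorithm

Fix $\eta>0$ and a finite number of iterations. Let $g_t,g_t'$ be independent standard Gaussian vectors. Starting from $x_0=\sqrt\eta g_0$ and $\tilde v_0=1+\eta$, define
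$$r_t=x_t+c_t(A^{\mathrm T}A)A^{\mathrm T}(y-Ax_t)+\sqrt\eta Vg_t',\qquad x_{t+1}=p_t(r_t)+\sqrt\eta g_{t+1},$$
$$c_t(\lambda)=\frac{\tilde v_t+\phi(\tilde v_t)}{\sigma^2+\tilde v_t\lambda},\qquad\tau_t=\phi(\tilde v_t)+\eta.$$
With $Y_t=X+\sqrt{\tau_t}Z$, the polynomial $p_t$ is chosen so that
$$\mathbb E[Zp_t(Y_t)]=0,\qquad\tilde v_{t+1}:=\mathbb E(p_t(Y_t)-X)^2+\eta\in[\psi(\tau_t),\psi(\tau_t)+2\eta].$$
Such a polynomial exists by Lemma 1. Polynomials are dense in $L^2(Y_t)$, and the constraint can be restored by subtracting a small linear term.

Put $q_t=x_t-x$, $h_t=r_t-x$, $b_t=V^{\mathrm T}q_t$, and $m_t=V^{\mathrm T}h_t$. Element-wise,
$$m_t=(1-\lambda c_t(\lambda))b_t+c_t(\lambda)\sqrt\lambda\,\tilde w+\sqrt\eta g_t',\tag{24}$$
where $\lambda$ is the vector of eigenvalues and $\tilde w\sim\mathcal N(0,\sigma^2I_N)$. Note that $\int\lambda c_t\,d\mu=1$.

### B. Asymptotic Gaussianity

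Consider empirical averages over the rows of
$$(x,\{g_s\},h_0,\dots,h_t)\qquad\text{and}\qquad(\lambda,\tilde w,\{g_s'\},b_0,\dots,b_t).$$
The test functions are polynomials, with coefficients continuous in $\lambda$. We claim that these averages converge in probability, and that in the limit $(h_s)$ and $(b_s)$ are centered Gaussian vectors independent of the other variables in their lists.

Suppose that the claim holds up to $h_{t-1}$. Let $Q,H,B,\mathsf M$ be the matrices with columns $q_s,h_s,b_s,m_s$ for $s<t$. Given the past, $V$ is uniform subject to $V(B,\mathsf M)=(Q,H)$ [1, Lemma 1]. Hence
$$b_t=(B,\mathsf M)a+\|q_t^\perp\|\frac{P^\perp G}{\|P^\perp G\|}.\tag{25}$$
Here $a$ and $q_t^\perp$ are the coefficient vector and the residual in the regression of $q_t$ on $(Q,H)$. The matrix $P^\perp$ projects onto the orthogonal complement of $(B,\mathsf M)$, and $G$ is a fresh standard Gaussian vector.

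The constraints $\mathbb E[Zp_s(Y_s)]=0$ give $N^{-1}q_s^{\mathrm T}h_{s'}\to0$ for $s\le t$ and $s'<t$. The limiting normalized Gram matrices of $Q$ and $\mathsf M$, and hence that of $H$, are at least $\eta I$ because of the perturbations. Thus, $a$ converges, and its $\mathsf M$-part tends to zero. Also, $\|P^\perp G\|^2/N\to1$, and $P^\perp G-G$ is a combination of the columns of $(B,\mathsf M)$ with vanishing coefficients.

These columns have bounded empirical moments, so the terms with vanishing coefficients are negligible. The law of large numbers for $G$ in (25) proves the claim for $b_t$.

The step for $h_t=Vm_t$ is the same, with the two lists interchanged. It uses $N^{-1}b_s^{\mathrm T}m_{s'}\to0$ for $s,s'\le t$, which follows from (24) and $\int(1-\lambda c_t)d\mu=0$. The limiting variances are $\tilde v_t$ for $b_t$ and, for $h_t$,
$$\int\big\{\tilde v_t(1-\lambda c_t)^2+\sigma^2\lambda c_t^2\big\}d\mu+\eta=\tau_t.$$

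### C. Evaluation of the MSE

By Lemma 1 and continuity, we can choose $t$, then $\eta$, and then a polynomial $p$, such that
$$R_N:=N^{-1}\|p(r_t)-x\|^2$$
converges in probability to a number smaller than $L:=\mathcal E(v_*)+\epsilon/2$.

Given $A$, each element of $p(r_t)-x$ is a polynomial of bounded degree in independent variables. Hypercontractivity [25, Sec. 3] bounds its $L^4$ norm by a constant times its $L^2$ norm, uniformly in $N$ and $A$. Thus, $\mathbb E[R_N^2|A]\le C^2\mathbb E[R_N|A]^2$, and
$$\mathbb E[R_N|A]\le L+C\,\mathbb E[R_N|A]\Pr(R_N>L|A)^{1/2}.$$
The conditional probability tends to zero in probability. Hence $\mathbb E[R_N|A]\le\mathcal E(v_*)+\epsilon$ with probability tending to one. Averaging $p(r_t)$ over the perturbations gives a polynomial in $y$ with bounded degree and no larger MSE. ∎

## Appendix C. Proof of Theorem 5

### A. Reduction to Graph Sums

Fix $D$. Let $a_i$ be the columns of $A$, and let $\kappa_l$ be the cumulants of $X$. Define symmetric tensors $\Phi_l(y)$ by
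$$\sum_l\frac{\langle\Phi_l(y),z^{\otimes l}\rangle}{l!}=\frac{e^{z\cdot y}}{\mathbb Ee^{z\cdot y}}.$$
Let $\Phi=(\Phi_l)_{l\le D}$, and let $\mathsf G=\mathbb E[\Phi\Phi^{\mathrm T}]$ act on symmetric tensors.

Every polynomial of degree at most $D$ can be written as $f=\sum_l\langle F_l,\Phi_l\rangle$, with $F_l=\mathbb E[\nabla^lf]/l!$. Integration by parts in $w$ gives $\sum_l\|F_l\|_{\mathrm F}^2\le C\,\mathbb Ef^2$. Thus, $\mathsf G\succeq C^{-1}I$, uniformly in $N$.

The generating function of $\mathsf G$ is
$$\exp\Big(\sigma^2z\cdot z'+\sum_i\sum_{p,q\ge1}\frac{\kappa_{p+q}}{p!\,q!}(a_i\cdot z)^p(a_i\cdot z')^q\Big).$$
Each block of $\mathsf G$ is therefore a fixed linear combination of symmetrized tensor products of $\sigma^2I$ and the operators
$$\kappa_{p+q}\sum_ia_i^{\otimes p}(a_i^{\otimes q})^{\mathrm T},\qquad p,q\ge1.\tag{26}$$
These have norms at most $|\kappa_{p+q}|\,\|A\|^{p+q}$, so $\mathsf G$ is also uniformly bounded. The vectors $c_i=\mathbb E[x_i\Phi]=(\kappa_{l+1}a_i^{\otimes l})_{l\le D}$ are bounded, and
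$$\mathrm{MMSE}_D(A)=1-\frac1N\sum_ic_i^{\mathrm T}\mathsf G^{-1}c_i.$$

By uniform polynomial approximation of the inverse, it suffices to show that $N^{-1}\sum_ic_i^{\mathrm T}\mathsf G^jc_i$ has a limit determined by $\mu$, for each $j$. This quantity is a fixed linear combination of sums
$$\frac1N\sum_{i:\mathsf V\to\{1,\dots,N\}}\ \prod_{(a,b)\in\mathsf E}S_{i(a)i(b)}\tag{27}$$
over multigraphs $(\mathsf V,\mathsf E)$. Each factor (26) gives a vertex, and the two copies of $c_i$ together give a root. The graph is connected, because $p,q\ge1$ lets us follow edges from any vertex through successive factors to the root. All degrees are even, because the odd cumulants vanish.

### B. Evaluation of the Graph Sums

We use a reduction of the kind employed for the universality of AMP in [20], [21]. Allow each edge in (27) to carry a power of $S$. We prove convergence for connected multigraphs with even degrees by induction on the number of edges. The graph without edges has value one.

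If a vertex has degree two and no loop, summing over its index merges two edges, and the induction hypothesis applies. Otherwise, either the graph is a single vertex with loops, or all degrees are at least four.

In these two cases, replace every label $S^l$ by $S^l-N^{-1}\mathrm{Tr}(S^l)I$. The centered sum tends to zero by Definition 3. This is immediate for a single vertex. In the other case $|\mathsf E|\ge2|\mathsf V|$, and the sum is
$$O\big(N^{-1+|\mathsf V|-|\mathsf E|/2+\epsilon|\mathsf E|}\big)=o(1)$$
for small $\epsilon$.

Expanding the centered sum gives the original sum plus sums over graphs in which at least one edge has been contracted, or a loop deleted. Their coefficients are signed products of normalized traces. These graphs are connected and have even degrees, so the induction is complete. This proves the existence of $e_D$.

Finally, let $\Psi$ be Haar. Then $A\Psi$ satisfies Assumption 2. It is also almost surely incoherent with spectrum $\mu$, by concentration on the sphere, polarization, and the Borel-Cantelli lemma. Hence it has the same limits $e_D$ as $A$, and Theorems 2 and 3 give the stated bounds. ∎
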